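# Sharp Landau damping for the linearized Vlasov–Poisson equation around BGK waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional Vlasov–Poisson equation linearized around periodic BGK waves with trapped particles. After the stationary and Galilean modes are removed, we prove that the electric field decays in $L^2$ at the rate $t^{-3/2}$, and that this rate is optimal. The result covers analytic waves of arbitrary amplitude with monotone profile and monotone period. It also covers the smooth small stable waves with uniform ion background of Bian, Grenier, Huang and Pausader. The main step for large waves is the absence of nonzero embedded eigenvalues, which we deduce from the accumulation of resonances at the separatrix.

## 1. Introduction and main results

Consider electrons on $\mathbb T=\mathbb R/2\pi\mathbb Z$ in a fixed ion background $\rho_+$,
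$$
\partial_tF+v\partial_xF-\partial_x\Phi\,\partial_vF=0,\qquad -\partial_x^2\Phi=\int_{\mathbb R}F\,dv-\rho_+(x).
$$
A BGK wave [BGK] is a steady state $F=\mu(H)$, $\Phi=U(x)$, where $H=v^2/2+U(x)$. Throughout, $U\in C^\infty(\mathbb T)$ has exactly two critical points, both nondegenerate: the minimum $U(0)=0$ and the maximum $U(x_*)=H_*$, with $0<x_*<2\pi$. The profile $\mu\in C^\infty([0,\infty))$ and its derivatives decay faster than any power.

Set $m=-\mu'(H)$ and $D=v\partial_x-U'\partial_v$. Call $f$ *neutral* if $\iint f=0$, and let $\mathcal Ef$ then be the mean-zero solution of $-(\mathcal Ef)'=\int f\,dv$. The linearized equation is
$$
\partial_tf+Df+mvE=0,\qquad E=\mathcal Ef,\qquad f|_{t=0}=f_0. \tag{1.1}
$$
It is well posed for neutral data in $L^1$, as a bounded perturbation of a transport equation.

The orbits of $D$ are *trapped* for $0<H<H_*$ and *passing* for $H>H_*$. The level $H=H_*$ is the separatrix. Let $T(H)$ be the period and $\Pi$ the average over orbits. For the decay estimate we need
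$$
T'(H)>0\qquad(0\le H<H_*). \tag{1.2}
$$
We treat two classes of waves.

**(I)** $U$ is real analytic and satisfies (1.2), $\mu'<0$, and $\mu$ is real analytic near $[0,H_*]$. No smallness is assumed.

**(II)** $\rho_+=1$, and the wave lies in a sufficiently small box $\mathcal{BB}_{\varepsilon_0}(\mu_0)$ of [BGHP, Definition 1.4], whose germ $\mu_0$ is in the stable case (S) of [BGHP, Theorem 1.7].

We use two facts about class (II). By definition, $U$ is even and increasing on $(0,\pi)$, $H_*\le\varepsilon_0$, and $\langle H\rangle^{1+j}|\mu^{(j)}|\le C(\mu_0)$ for $j\le4$. By the cited theorem, for every neutral $f_0$ with $\langle v\rangle^3f_0\in L^\infty$ there are $E_0,E_1\in L^2(\mathbb T)$ such that
$$
\int_0^\infty\|E(t)-E_0-tE_1\|_{L^2}^2\,dt<\infty. \tag{1.3}
$$

Let $Y$ be the space of $C^2$ functions with finite norm $\|f\|_Y=\sum_{|\alpha|\le2}\|\langle v\rangle^{N_0}\partial^\alpha f\|_\infty$, where $N_0$ is a large absolute constant.

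**Theorem 1.1.** *Let the wave belong to class (I) or (II). For every neutral $f_0\in Y$ there are $E_0,E_1\in L^2(\mathbb T)$ such that*
$$
\|E(t)-E_0-tE_1\|_{L^2}\lesssim\langle t\rangle^{-3/2}\|f_0\|_Y,\qquad t\ge0. \tag{1.4}
$$
*In class (I) we have $E_1=0$, and $E_0=0$ if $\Pi f_0=0$. For every wave in either class there is a neutral $f_0\in C_c^\infty$ with*
$$
\limsup_{t\to\infty}\,t^{3/2}\|E(t)-E_0-tE_1\|_{L^2}>0. \tag{1.5}
$$

Class (I) rests on the next theorem. It requires neither (1.2) nor monotonicity of $\mu$ in the trapped region.

**Theorem 1.2.** *Suppose that $U$ is real analytic, $\mu$ is real analytic near $[0,H_*]$, and $\mu'\ne0$ on $[H_*,\infty)$. Let $\lambda\in\mathbb R\setminus\{0\}$. If a neutral $f\in L^1$ satisfies $(i\lambda+D)f+mv\,\mathcal Ef=0$ in distributions, then $f=0$.*

**Remark 1.3.**

1. Class (I) contains $U=a(1-\cos x)$, $\mu=ce^{-\beta H}$ for all $a,c,\beta>0$. The background is determined by the Poisson equation, and it is positive for large $c$.
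2. If $\rho_+$ is constant, $U$ solves an autonomous equation, which is analytic when $\mu$ is analytic near $[0,H_*]$. Theorem 1.2 therefore also applies to large waves with uniform background.
3. The bound (1.4) is integrable in time. By Duhamel's formula, $f(t)$ equals an affine function of $t$ plus $e^{-tD}f_+$, up to $O(t^{-1/2})$ in $L^2$; see (5.3).
4. All results concern the linearized equation. Only class (II) uses [BGHP].

### 1.1. Background and related results

Around homogeneous equilibria, Landau damping is known even for the nonlinear equation [MV]. Around BGK waves, the available linear results give no rate.

Guo and Lin [GL] constructed spectrally stable waves whose profile is constant in the trapped region. Després [De] proved that the field tends to zero for Boltzmann profiles, under a smallness condition. Hadžić and Moreno [HM] excluded embedded eigenvalues for general profiles, assuming (1.2) and a small spatial period. They deduced decay in time average for monotone profiles. Weder [We] proved convergence of the field to zero for data in the absolutely continuous subspace. Bian, Grenier, Huang and Pausader proved (1.3) and left pointwise decay in time open [BGHP, Remark 1.8].

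Theorem 1.1 supplies this decay, at the optimal rate. For analytic waves, Theorem 1.2 removes both the smallness and the period condition of [HM].

Algebraic rates were predicted in [BOY]. They were proved for the Vlasov–HMF model, whose interaction has finite rank, in [FHR]. In wells without a separatrix, rates are known for pure transport [CL, HRSS] and for small gravitating shells around a point mass [HS].

### 1.2. New difficulties and ingredients

We start from an idea of Dahne and Jia [DJ], developed for the Euler equation around a dipole. At every nonzero frequency, infinitely many resonant orbits accumulate at the separatrix. Their periods are equally spaced, while the area occupied by orbits of large period is exponentially small. Polynomial losses in the period are therefore harmless.

As in [DJ], we use this to sum the resonances, to turn a null vector on the continuous spectrum into an eigenfunction, and to expand at zero frequency in powers of $D^{-1}$.

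In [DJ] the absence of embedded eigenvalues is a separate input, specific to the dipole. Our main new observation is that for Vlasov–Poisson the accumulating resonances themselves exclude eigenvalues.

### 1.3. Main ideas of the proof

Near the saddle, the transport equation has a distinguished regular solution. Following it around an orbit produces a mismatch $A$, and for an eigenfunction $A$ vanishes at every passing resonance. If $A$ were analytic, it would vanish identically. However, the potential of an eigenfunction is not known to be analytic at the saddle.

We write the potential as a superposition of functions holomorphic in discs of all small radii, with weights controlled by $A$. Subtracting Taylor polynomials, in the manner of Sawyer's method for unique continuation [Sa], gives weighted estimates of every order. These force the weights to vanish. The trace of the eigenfunction above the saddle then yields a bounded entire function of $v$. Liouville's theorem and an Abel equation complete the proof.

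For the decay we use a Volterra equation for the field, as in [FHR, BGHP]. Its kernel decays like $t^{-3/2}$ because of square-root singularities at turning points.

### 1.4. Organization and notation

Section 2 estimates the free flow, and Section 3 proves Theorem 1.2. Section 4 establishes the limiting absorption principle, and Section 5 proves Theorem 1.1.

We write $L^2_0$ for the mean-zero functions in $L^2(\mathbb T)$, $B_s$ for the open disc $|y|<s$ in $\mathbb C$, and $\widehat G(z)=\int_0^\infty e^{-zt}G(t)\,dt$. Constants may depend on the wave.

## 2. Bounds on coordinates and the free flow

### 2.1. Bounds on coordinates

There are three families of orbits: trapped, passing to the right, and passing to the left. Set $\omega=2\pi/T$. Let $Z(H,\theta)$ be the point reached at time $\theta/\omega$ from $(0,\pm\sqrt{2H})$, with the plus sign for trapped orbits. Then
$$
D=\omega\partial_\theta,\qquad dx\,dv=\frac T{2\pi}\,dH\,d\theta .
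$$
We write $g_k(H)$ for the Fourier coefficients in $\theta$. For $h=h(x)$,
$$
(vh)_k=\frac1T\int_{\mathbb T}h(x)s_k(x,H)\,dx,\qquad s_k=\sum\operatorname{sgn}(v)e^{-ik\theta}, \tag{2.1}
$$
where the sum runs over the points of the orbit above $x$. As a function of $H$, $s_k$ is continuous, and it vanishes for $H\le U(x)$.

On each family choose a partition of unity $\chi_J(H)$, subordinate to intervals $J$ with bounded overlap. We require that $d=|J|\sim\min(H,|H-H_*|,1)$ on $J$ and that $\operatorname{dist}(J,\{0,H_*\})\ge2d$. With $\delta=d\,\partial_H$, we also require $|\delta^i\chi_J|\le C_i$.

Call $J$ *central* if $J\subset(0,H_*/2)$. Set $\ell=1$ for central $J$, and $\ell=2+|\log d|+\sup J$ otherwise.

**Lemma 2.1.** *Assume (1.2). On $J$, for $i=1,2$, the following hold.*

*(a) $\omega^{\pm1}+|\delta^i\omega^{\pm1}|\lesssim\ell$ and $|\delta^i\omega'|\lesssim|\omega'|$. Moreover, $|\omega'|\sim1$ if $J$ is central, and $d|\omega'|\gtrsim\ell^{-2}$ otherwise.*

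*(b) $|\delta^iZ|\lesssim1$. If $J$ is central, $|Z|+|\delta^iZ|\lesssim\sqrt d$.*

*(c) For $H>U(x)$ and $\sigma=\min(1,(H-U(x))/d)$,*
$$
|s_k|\le2,\qquad|\delta s_k|\lesssim\ell^C|k|\sigma^{-1/2},\qquad|\delta^2s_k|\lesssim\ell^C\big(|k|\sigma^{-3/2}+k^2\sigma^{-1}\big).
$$

*Proof.* Let $T_+$ be the time a trapped orbit spends in $x>0$. In a Morse coordinate at $x=0$, one sees that $T$ is smooth in $H$, and that $T_+$ and $Z$ are smooth in $\sqrt H$. For passing orbits, $T=\int_{\mathbb T}(2(H-U))^{-1/2}dx$. Thus $T'<0$ and $|T^{(i)}|\sim H^{-1/2-i}$ at infinity. Together with smooth dependence of the flow on its data, this proves (a) and (b) away from the separatrix.

By the isochore Morse lemma [CV], there are smooth area-preserving coordinates $(\xi,\eta)$ near the saddle in which $\xi\eta$ is a smooth function of $H$ with a simple zero at $H_*$. The flow is $(\xi e^{\nu t},\eta e^{-\nu t})$, with $\nu(H)>0$ smooth. An orbit crosses the box $|\xi|,|\eta|\le c$ in time $\nu^{-1}\log(c^2/|\xi\eta|)$.

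Hence $T$, $T_+$, and the times of entry into and exit from the box have the form
$$
c_1(H)\log|H-H_*|+c_2(H), \tag{2.2}
$$
with $c_1,c_2$ smooth up to $H_*$ on each side, and $c_1(H_*)<0$ for $T$. This proves (a).

The time $t$ since the last entry or exit therefore has bounded $\delta$-derivatives at fixed $\theta$. Outside the box, $t$ is bounded. Inside, $d\cdot t$ is bounded, so $\log|\eta|=\log c-\nu t$ and $\log|\xi|=\log|\xi\eta|-\log|\eta|$ have bounded $\delta$-derivatives. This proves (b).

For (c), take $x\in[x_*-2\pi,x_*]$ and set $t_x=\int_0^x(2(H-U))^{-1/2}$. The angles in (2.1) are $\pm\omega t_x$ or $\omega(T_+-t_x)$. Differentiate under the integral and split it at $H-U=d$. Where $H-U<d$ we have $|U'|\gtrsim\sqrt d$. Hence $|\delta^it_x|\lesssim T+\sigma^{1/2-i}$, and (c) follows. ∎

The expansion (2.2) does not use (1.2).

**Lemma 2.2.** *Condition (1.2) holds for $U=a(1-\cos x)$, and in class (II) when $\varepsilon_0$ is small.*

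*Proof.* We use the classical formula [CW]
$$
HT'(H)=\oint\frac{U'^2-2UU''}{2U'^2}\,dt .
$$
The numerator has derivative $-2UU'''$. So (1.2) holds if $U$ is even, $U'''<0$ on $(0,\pi)$, and $U''''(0)<0$. These conditions are $C^4$-open among even functions, and $1-\cos x$ satisfies them.

In class (II), $V=U/H_*$ solves $V''=G(V)$, where $G(s)=H_*^{-1}\big(1-\int\mu(v^2/2+H_*s)\,dv\big)$. The function $G$ has a zero in $[0,1]$, $G'=O(1)$, and $G'',G'''=O(H_*)$. Thus $V$ is bounded in $C^5$. Every limit as $H_*\to0$ is a periodic solution of a linear equation with constant coefficients, increasing from $0$ to $1$ on $[0,\pi]$. Hence $V\to(1-\cos x)/2$ in $C^4$. ∎

### 2.2. Bounds on the free flow

For $j\ge0$, let $(-D)^{-j}$ multiply $g_k$ by $(-ik\omega)^{-j}$ if $k\neq0$, and by zero if $k=0$. Define
$$
\mathcal S_j(t)g=\mathcal Ee^{-tD}(-D)^{-j}g,\qquad K_j(t)h=\mathcal S_j(t)(mvh),\quad h\in L_0^2 .
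$$

**Proposition 2.3.** *Assume (1.2). For $0\le j\le4$,*
$$
\|\mathcal S_j(t)g\|_{L^2}\lesssim\langle t\rangle^{-3/2}\|g\|_Y,\qquad\|K_j(t)\|_{L_0^2\to L_0^2}\lesssim\langle t\rangle^{-3/2}.
$$
*For fixed $\chi\in C_c^\infty((0,H_*))$ and $n\geq1$,*
$$
\|\mathcal S_j(t)(\chi(H)e^{in\theta})\|_{L^2}\lesssim n^{-1}\log(2n)\langle t\rangle^{-3/2}. \tag{2.3}
$$

*Proof.* Let $\|g\|_Y=1$, or let $g=mvh$ with $\|h\|_2=1$. For $\psi\in H^1(\mathbb T)$ with $\|\psi'\|_2=1$, we have $\langle\mathcal S_j(t)g,\psi'\rangle=\sum_JI_J$, where
$$
I_J=\sum_{k\ne0}\int\chi_J(-ik\omega)^{-j-1}g_k\overline{(v\psi')_k}\,e^{-ik\omega t}\,T\,dH .
$$
Set $\Lambda=td\inf_J|\omega'|$. Set $\beta_J=d^{3/2}$ for central $J$, and $\beta_J=d\,\ell^C\langle\sup J\rangle^{-N_0/2}$ otherwise.

*Step 1: Large modes.* We have $\|vh\|^2_{L^2(H\in J)}\lesssim d(\sup J)^{1/2}\|h\|_2^2$. For $g\in Y$ and central $J$, we also have $\|(1-\Pi)g\|_{L^2(H\in J)}\lesssim d$. By Parseval's identity, the modes $|k|\ge n$ contribute $O(\beta_J/n)$ to $I_J$. We use this with $n=1$ if $\Lambda<2$, and with $n=\Lambda^2$ otherwise.

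*Step 2: A single mode.* Let $\Lambda\ge2$ and $g=mvh$. By (2.1), the $k$th term of $I_J$ equals
$$
k^{-j-1}\iint h(x')\overline{\psi'(x)}\Big(\int ae^{-ik\omega t}dH\Big)dx\,dx',\qquad a=c\,\chi_J\omega^{-j}m\,s_k(x',H)\overline{s_k(x,H)} .
$$
Put $H_0=\max(U(x),U(x'))$. For $g\in Y$ there is no $x'$ integral, $a=c\chi_J\omega^{-j-1}g_k\overline{s_k}$, and $H_0=U(x)$.

In both cases $a$ is continuous and vanishes for $H\le H_0$. With $\sigma=\min(1,(H-H_0)/d)$, Lemma 2.1 gives
$$
|a|\lesssim a_J,\qquad|\delta a|\lesssim a_J|k|\sigma^{-1/2},\qquad|\delta^2a|\lesssim a_J\big(|k|\sigma^{-3/2}+k^2\sigma^{-1}\big).
$$
Here $a_J=\beta_J/d$ for noncentral $J$. For central $J$, $a_J=1$ if $g=mvh$, and $a_J=\sqrt d$ if $g\in Y$.

Integrate by parts once. Estimate the region $\sigma<(|k|\Lambda)^{-1}$ absolutely, and integrate by parts again on its complement. This yields
$$
\Big|\int ae^{-ik\omega t}dH\Big|\lesssim d\,a_J\Big(|k|^{-1/2}\Lambda^{-3/2}\mathbf 1_{\operatorname{dist}(H_0,J)\le d}+\Lambda^{-2}\log(|k|\Lambda)\,\mathbf 1_{H_0\le\sup J}\Big). \tag{2.4}
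$$
Together with Step 1, this proves (2.3).

*Step 3: Summation.* Multiply (2.4) by $|k|^{-1}$ and sum over $|k|<\Lambda^2$. For noncentral $J$ we obtain
$$
|I_J|\lesssim\beta_J\langle\Lambda\rangle^{-3/2}\lesssim\ell^3\beta_J\langle t\rangle^{-3/2}. \tag{2.5}
$$
This is summable because $d$ is exponentially small in $\ell$ near the separatrix and $N_0$ is large.

For central $J$ we have $\Lambda\sim td$. The intervals with $\Lambda<2$ contribute $\sum d^{3/2}\lesssim\langle t\rangle^{-3/2}$. On the others, the second term of (2.4) is supported in $|x|+|x'|\lesssim\sqrt d$. Together with the large modes, it contributes
$$
\sum d^{3/2}\Lambda^{-2}\log^2\Lambda\lesssim t^{-3/2}\sum\Lambda^{-1/2}\log^2\Lambda\lesssim t^{-3/2}.
$$

The first term of (2.4) is supported where $H_0\sim d$. For $g=mvh$, its sum over $J$ is a kernel bounded by $Ct^{-3/2}(|x|+|x'|)^{-1}$, and Hilbert's inequality applies. For $g\in Y$, the sum is bounded by $Ct^{-3/2}$. ∎

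## 3. Absence of embedded eigenvalues

In this section the hypotheses of Theorem 1.2 are in force. Write $\mathcal Ef=\phi'$, with $\phi\in C^1(\mathbb T)$. Constants may depend on $\lambda$ and $\phi$.

### 3.1. The resonant orbits

An orbit is *resonant* if $\lambda T\in2\pi\mathbb Z$. There are countably many, since $T$ is analytic and nonconstant on each family. On every other orbit let $u$ be the unique periodic solution of
$$
(D+i\lambda)u=i\lambda\phi . \tag{3.1}
$$
Then $f=m(u-\phi)$ almost everywhere, and
$$
\phi''=\int m(\phi-u)\,dv. \tag{3.2}
$$
The coefficient $f_k=-mk\omega\phi_k/(k\omega+\lambda)$ is locally integrable, so $m\phi_k=0$ wherever $k\omega=-\lambda$. Consequently:

**(R)** On a resonant orbit that is passing or close to the separatrix, every solution of (3.1) is periodic.

On $0<x<2\pi$ we use the coordinate
$$
y=\operatorname{sgn}(x-x_*)\sqrt{2(H_*-U)}\in(-y_0,y_0),\qquad y_0=\sqrt{2H_*}.
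$$
The function $p=dx/dy$ is positive, analytic and integrable. Orbits are level sets of $q=y^2-v^2=2(H_*-H)$, and we regard $m$ as a function of $q$. A passing orbit crosses $y=0$ with velocity $w$, where $q=-w^2$. A trapped orbit turns at $y=\pm\sqrt q$.

**Lemma 3.1.** *The function $b(w)=u|_{y=0,\,v=w}$ extends holomorphically to $\mathbb C\setminus[-iy_0,iy_0]$. It is bounded at infinity and grows at most logarithmically at $\pm iy_0$.*

*Proof.* Set $v=w\sqrt{1+y^2/w^2}$, $t(x)=\int_{x_*}^xdx/v$, and $\mathsf T=t(x_*+2\pi)$. For real nonresonant $w$,
$$
b(w)=\frac{i\lambda}{e^{i\lambda\mathsf T}-1}\int_{x_*}^{x_*+2\pi}e^{i\lambda t(x)}\phi(x)\frac{dx}v .
$$
The numerator and denominator are holomorphic off the segment. For nonreal $w$, $\operatorname{Im}(1/v)$ has a strict constant sign, so the denominator does not vanish. Its real zeros are simple and are cancelled by (R). At infinity, $b$ tends to the mean of $\phi$.

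Near $\pm iy_0$, $\operatorname{Im}t(x)$ is monotone and $|\operatorname{Im}\mathsf T|\gtrsim1$. Hence $|b|\lesssim\int dx/|v|\lesssim\log(1/|w^2+y_0^2|)$. ∎

### 3.2. The regular solution near the saddle

Fix $0<y_1<y_0$, and set
$$
\Omega_r=\{y\in\mathbb C:\operatorname{dist}(y,[-y_1,y_1])<r\},\qquad X=[-r,r]\cup[-ir,ir].
$$
For small $r$, $p$ is holomorphic with $\operatorname{Re}p>0$ near $\overline\Omega_r$, and $m$ is holomorphic near $\{y^2:y\in\overline\Omega_r\}$. The constants in this subsection are independent of small $r$. Write $L(w)=\log(2+1/|w|)$.

For $w\neq0$, continue $v=\sqrt{\eta^2+w^2}$ along $\eta\in[0,y]$, starting from $v=w$. If the segment meets $\pm iw$, choose either continuation. The solution of (3.1) with $h$ in place of $\phi$ and value $c$ at $y=0$ is
$$
W(y,w;c,h)=e^{-i\lambda\tau(y,w)}\Big(c+i\lambda\int_0^ye^{i\lambda\tau(\eta,w)}h(\eta)\frac{p\,d\eta}v\Big),\qquad\tau(y,w)=\int_0^y\frac{p\,d\eta}v .
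$$
Since $|v|^2\ge\big||\eta|^2-|w|^2\big|$, we have
$$
\int_0^y\Big|\frac{p\,d\eta}v\Big|\lesssim L(w),\qquad|\operatorname{Im}\tau|\lesssim1. \tag{3.3}
$$
For the second bound, $p(0)$ contributes $p(0)\operatorname{arsinh}(y/w)$, whose imaginary part is bounded. The difference $p-p(0)$ contributes $O(1)$.

On the complex loop $(y,v)=(iw\sin\vartheta,w\cos\vartheta)$, the equation becomes
$$
\partial_\vartheta u=\lambda p\,(u-h).
$$
Since $\operatorname{Re}p>0$ and $\lambda\ne0$, it has a unique $2\pi$-periodic solution. Let $\mathcal Rh(w)$ be its value at $\vartheta=0$. Then
$$
\mathcal Rh(w)=\int_0^{2\pi}h(iw\sin\vartheta)\,k(w,\vartheta)\,d\vartheta,
$$
with $k$ bounded and holomorphic in $w$ near $i\overline\Omega_r$.

The value of the same solution at $\vartheta=\pi$ is $\mathcal Rh(-w)$. Therefore
$$
W(y,w;\mathcal Rh(w),h)=W(y,-w;\mathcal Rh(-w),h)\qquad\text{at }y=\pm iw. \tag{3.4}
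$$
Using opposite branches of $v$ in the two terms, define
$$
\mathcal Uh(y,q)=\sum_\pm W(y,\pm w;\mathcal Rh(\pm w),h),\qquad q=-w^2 .
$$
By (3.4), this does not depend on the choice of continuation. The corresponding density is
$$
\mathcal Nh(y)=\int_{-r^2}^{y^2}m(q)\,\mathcal Uh(y,q)\frac{dq}{2\sqrt{y^2-q}}+\int_{\mathbb R\setminus[-r,r]}m(-w^2)\,W(y,w;0,h)\frac{w\,dw}v .
$$
The first path is the arc from $-r^2$ to $y^2$ in $[-r^2,0]\cup[0,y^2]$, and the square root is principal.

Let $\Sigma=X\cup O$, where $O=\Omega_r$ or $O=B_s$ with $0\le s\le r$. Let $\mathcal C(\Sigma)$ be the Banach space of bounded functions on $\Sigma$ that are continuous on lines through $0$ and holomorphic in $O$.

**Lemma 3.2.** *For $h\in\mathcal C(\Sigma)$, the function $\mathcal Nh$ is holomorphic in $O$, and*
$$
|\mathcal Nh(y)|\lesssim\sup\{|h(\eta)|:\eta\in[-y,y]\cup[-ir,ir]\}.
$$

*Proof.* The bound follows from (3.3), since $\int|m|L(q)|y^2-q|^{-1/2}|dq|\lesssim1$ along all the paths involved.

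Let $O^2=\{y^2:y\in O\}$ and $q\in O^2\setminus\{0\}$. The surface $\{v^2=y^2-q,\ y\in O\}$ retracts onto the loop above, and $dy/v$ is holomorphic on it. The regular solution is therefore single valued on this surface. Its sum $\mathcal Uh$ over the two sheets is then single valued in $y$.

Integration along paths avoiding the branch points shows that $\mathcal Uh$ is jointly holomorphic where $q\ne0,y^2$. By (3.3) these singularities are removable. Thus $\mathcal Uh$ is holomorphic on $O\times O^2$.

Take $q_0\in O^2$ with $q_0<0$, and let $y\in O$ with $y^2\notin(-\infty,q_0]$. The part of the first integral beyond $q_0$ is a Riemann–Liouville integral of a holomorphic function on the star-shaped set $O^2$. It is therefore holomorphic in $y$. The remaining integrals have holomorphic integrands. Now let $q_0$ decrease to $\inf(O^2\cap\mathbb R)$. ∎

The same argument extends $M(y)=\int m\,dv$ to $X\cup\Omega_r$ as a bounded function, holomorphic in $\Omega_r$. Define, with radial integrals,
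$$
\mathcal Ih(y)=\int_0^yp(\eta)\int_0^\eta p(\eta')h(\eta')\,d\eta'd\eta,\qquad\mathcal V=\mathcal I(M-\mathcal N).
$$
In the norm $\sup e^{-\beta|y|}|h|$, Lemma 3.2 gives $\|\mathcal V\|\le C(re^{\beta r}+\beta^{-1})$. Choose $\beta$ large and then $r$ small. Then $\|\mathcal V\|\le1/2$ on every $\mathcal C(\Sigma)$.

Decreasing $r$, we arrange that $m\neq0$ and $|dT/d\log|q||\sim1$ for $0<|q|\le r^2$; see (2.2). We also arrange that $q=\pm r^2$ are not resonant.

### 3.3. A decomposition of the potential

For real $0<|w|<r$, the deviation of $u$ from the regular solution is measured by
$$
g_1(w)=b(w)-\mathcal R\phi(w),\qquad g_2(w)=u|_{y=w,\,v=0}-\tfrac12\,\mathcal U\phi(w,w^2).
$$
The first expression needs values of $\phi$ on $[-ir,ir]$, which we choose in the next lemma. Let $\|h\|_*$ denote the sum of the supremum and the radial Lipschitz constant of $h$.

**Lemma 3.3.** *For small $r$, the function $\phi$ has an extension to $X$ with $\|\phi\|_*<\infty$ such that*
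$$
\phi=\Phi_0+\sum_{j=1}^2\int_{-r}^rg_j(w)\Phi_{j,w}\,dw\qquad\text{on }X. \tag{3.5}
$$
*Here $\Phi_0\in\mathcal C(X\cup\Omega_r)$ and $\|\Phi_0\|_*<\infty$, while $\Phi_{j,w}\in\mathcal C(X\cup B_{|w|})$ and $\|\Phi_{j,w}\|_*\lesssim|w|L(w)$.*

*Proof.* The function $u$ is integrable near the separatrix, and $|u|$ varies by $O(T)$ on each orbit. Since $T\sim L(w)$ and $|dH|=|w\,dw|$, every bounded extension satisfies
$$
\int_{-r}^r|g_j(w)|\,|w|L(w)\,dw<\infty. \tag{3.6}
$$
Set $\kappa_1(y,w)=m(-w^2)e^{-i\lambda\tau(y,w)}w/v$. For real $y$ with $y/w>1$, set
$$
\kappa_2(y,w)=\frac{2|w|\,m(w^2)}{\sqrt{y^2-w^2}}\cos\Big(\lambda\int_w^y\frac{p\,d\eta}{\sqrt{\eta^2-w^2}}\Big),
$$
and set $\kappa_2=0$ elsewhere. For $|w|<r$, both kernels are holomorphic in $B_{|w|}$ and are bounded by $C|w|\,\big||y|^2-w^2\big|^{-1/2}$. Hence $\|\mathcal I\kappa_j(\cdot,w)\|_*\lesssim|w|L(w)$.

On each orbit, two solutions of (3.1) differ by a homogeneous solution. Thus, for any continuous extension and almost every $y\in[-r,r]$,
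$$
\int mu\,dv=\mathcal N\phi+\int_{|w|>r}b\,\kappa_1\,dw+\sum_j\int_{-r}^rg_j\kappa_j\,dw .
$$
Integrating (3.2) twice gives
$$
\phi=\mathcal V\phi+\phi_0-\sum_j\int_{-r}^rg_j(w)\,\mathcal I\kappa_j(\cdot,w)\,dw, \tag{3.7}
$$
where
$$
\phi_0=\phi(x_*)+\phi'(x_*)\int_0^yp-\mathcal I\int_{|w|>r}b\,\kappa_1\,dw .
$$
By Lemma 3.1, $b$ is bounded for real $|w|\geq r$, so $\phi_0\in\mathcal C(X\cup\Omega_r)$.

On $[-ir,ir]$, equation (3.7) involves the unknown $\phi$ only through its values on that segment. The term containing $\mathcal R\phi$ has norm $O(r^2L(r))$. For small $r$, the equation is therefore a contraction there, and we use it to define the extension.

Now (3.7) holds on all of $X$. Set $\Phi_0=(1-\mathcal V)^{-1}\phi_0$ and $\Phi_{j,w}=-(1-\mathcal V)^{-1}\mathcal I\kappa_j(\cdot,w)$. Formula (3.5) follows from (3.6), and the Lipschitz bounds follow from the integral equations. ∎

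From now on $r$ is fixed, and constants may depend on it.

### 3.4. Vanishing of the singular part

Let $h\in\mathcal C(X\cup B_s)$ be extended boundedly to $(-y_0,y_0)$, and include this bound in $\|h\|_*$. For $\pm\operatorname{Re}w\ge0$ and $w\in(X\cup B_s)\setminus\{0\}$, define the mismatch at the bottom of the well:
$$
A_\pm h=W(y_0,w;\mathcal Rh(w),h)-W(-y_0,w;\mathcal Rh(w),h).
$$
The paths are real, and $v$ is continuous in $w$ on the closed half-plane. By (3.4), the values at $w=i\zeta$ and $w=-i\zeta$ agree for real $\zeta$. So $A_\pm h$ is a function of $q=-w^2$.

**Lemma 3.4.** *The function $A=A_\pm h$ is holomorphic in $B_{s^2}$. If $q,q'$ both lie in $[-r^2,r^2]$ or both lie in $B_{s^2}$, and $0<|q-q'|\le|q|/2$, then*
$$
|A(q)|+\Big|\frac q{q-q'}\Big|^{1/2}|A(q)-A(q')|\lesssim L(q)\|h\|_* . \tag{3.8}
$$
*For $s>0$, the function $\zeta\mapsto A(s^2\zeta)$ has $C^{1/2}$ norm $O(L(s)\|h\|_*)$ on $B_1$ and on $[-r^2/s^2,r^2/s^2]$.*

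*Proof.* Write $A=\alpha(w)\mathcal Rh(w)+\alpha_h(w)$, where $\alpha=e^{-i\lambda\tau(y_0,w)}-e^{-i\lambda\tau(-y_0,w)}$. Both $\alpha$ and $\alpha_h$ are holomorphic in the open half-plane, where
$$
\int_{-y_0}^{y_0}|\partial_w(1/v)|\,p\,dy=\int\frac{|w|\,p\,dy}{|y^2+w^2|^{3/2}}\lesssim|w|^{-1/2}|\operatorname{Re}w|^{-1/2}.
$$
By (3.3), which also holds on these paths, their derivatives obey the same bound, with an extra factor $L(w)\|h\|_*$ for $\alpha_h$. Integrating gives $C^{1/2}$ bounds up to the imaginary axis. Since $\mathcal Rh$ is Lipschitz on each axis and on $B_s$, we obtain (3.8).

Morera's theorem gives holomorphy across the positive $q$-axis, and the logarithmic bound removes $q=0$. The last assertion follows from (3.8) for $|q|\ge s^2/2$, the maximum principle, and Cauchy's estimates. ∎

**Lemma 3.5.** *Let $a$ be holomorphic in $B_1$, with $C^{1/2}$ norm at most $1$ on $\overline B_1$ and on $[-R,R]$, where $R\ge1$. For $n\ge1$, let $P_N$ be its Taylor polynomial of degree less than $N=\lceil n/2\rceil$. On each half of $[-R,R]\setminus\{0\}$, the function*
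$$
\varrho=|\zeta|^{-n/2}(a-P_N)
$$
*has $C^{1/20}$ norm at most $Cn^{-1/40}$ in the variable $\log|\zeta|$. The constant is absolute.*

*Proof.* The Lebesgue–Jackson estimate for Fourier partial sums gives $|a-P_N|\lesssim N^{-1/2}\log(2N)$ on the unit circle. By Schwarz's lemma, this also bounds $\varrho$ for $|\zeta|\le1$.

Bernstein's inequality on dyadic blocks gives $|P_N'|\lesssim N^{1/2}\log(2N)$ on the circle. Outside the disc the same bound holds with a factor $|\zeta|^{N-2}$. For $\zeta>1$, therefore,
$$
|P_N(\zeta)-P_N(1)|\lesssim N^{-1/2}\log(2N)\,\zeta^{N-1},\qquad|a(\zeta)-a(1)|\le(\zeta-1)^{1/2}\le n^{-1/2}\zeta^{n/2}.
$$
The case $\zeta<-1$ is the same. Thus $|\varrho|\lesssim n^{-1/4}$.

Next, the $C^{1/2}$ norm of $\varrho$ in $\log|\zeta|$ is $O(n^2)$. For $|\zeta|\ge1$ this is immediate, since the Taylor coefficients have modulus at most $1$. For $|\zeta|\le1$, the holomorphic function $(a-P_N)/\zeta^N$ has $C^{1/2}$ norm $O(N^2)$ on the circle, and hence in the disc by the Hardy–Littlewood theorem.

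Finally, $\min(n^{-1/4},n^2\sigma^{1/2})\le n^{-1/40}\sigma^{1/20}$ for all $\sigma>0$. ∎

**Proposition 3.6.** *We have $g_1=g_2=0$ almost everywhere.*

*Proof. Step 1: The mismatch controls $g_j$.* The function $u$ has zero mismatch. On passing orbits this gives
$$
A_{\operatorname{sgn}w}\phi(-w^2)=-\alpha(w)g_1(w),\qquad|\alpha|=2|\sin(\lambda T/2)|.
$$
On the trapped orbit $q=\zeta^2$, $\zeta>0$, let $\tau_1,\tau_2$ be the travel times from the turning points $\pm\zeta$ to the bottom of the well. Then $\tau_1+\tau_2=T/2$, and
$$
A_\pm\phi(\zeta^2)+g_2(\zeta)e^{\mp i\lambda\tau_1}-g_2(-\zeta)e^{\pm i\lambda\tau_2}=0. \tag{3.9}
$$
The determinant of this system has modulus $2|\sin(\lambda T/2)|$. In all cases, for each sign of $w$,
$$
g_j\sin(\lambda T/2)=c_+A_+\phi+c_-A_-\phi, \tag{3.10}
$$
where $c_\pm$ are bounded and Lipschitz in $\log|q|$, by (2.2).

By (R), periodic solutions also exist at resonances, so the right side of (3.10) vanishes there. In particular, $A_\pm\phi$ vanish at a sequence of negative $q$ tending to zero.

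The zeros of $\sin(\lambda T/2)$ are uniformly simple in $\log|q|$. Suppose a function of $\log|q|$ vanishes at these zeros and has local $C^{1/20}$ norm at most $B$. Its quotient by the sine then has $L^1$ norm $O(B)$ on each unit interval.

*Step 2: Weighted estimates.* Set
$$
\mathcal M_n=\sum_j\int_{-r}^r|g_j(w)|\,|w|^{-n-1/2}\,dw .
$$
Step 1 and (3.8), with $h=\phi$ and $s=0$, give $\mathcal M_0<\infty$.

Suppose $\mathcal M_{n-1}<\infty$. On the real axis outside $[-r,r]$, extend $\Phi_{j,w}$ by zero and replace $\Phi_0$ by $\phi$. Apply $A_\pm$ to (3.5). Use Lemmas 3.4 and 3.5 on each term, with $s=|w|$ for $\Phi_{j,w}$ and $s=r$ for $\Phi_0$.

We obtain polynomials $Q_\pm$ of degree less than $n/2$ such that the $C^{1/20}$ norm of $|q|^{-n/2}(A_\pm\phi-Q_\pm)$, in $\log|q|$, is at most
$$
Cn^{-1/40}\Big(r^{-n}+\sum_j\int|g_j|\,|w|^{1-n}L(w)^2\,dw\Big)\le Cn^{-1/40}(r^{-n}+\mathcal M_{n-1}).
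$$
The integrals defining the coefficients of $Q_\pm$ converge by Cauchy's estimates and the same bound.

Since $A_\pm\phi$ vanish along a sequence tending to zero, $Q_\pm=0$. Multiply (3.10) by $|q|^{-n/2}=|w|^{-n}$, apply Step 1, and sum the unit intervals with the weight $|w|^{1/2}$. This gives
$$
\mathcal M_n\le Cn^{-1/40}(r^{-n}+\mathcal M_{n-1}),
$$
with $C$ independent of $n$.

By induction, every $\mathcal M_n$ is finite. Since $\mathcal M_{n-1}\le r\mathcal M_n$, we obtain $\mathcal M_n\le r^{-n}$ for all large $n$. Hence $g_j=0$ almost everywhere on $(-r,r)$. ∎

### 3.5. Proof of Theorem 1.2

*Step 1: The function $b$ is constant.* By Proposition 3.6, $\phi=\Phi_0$ on $X$, so $\phi$ is analytic near $y=0$. Moreover, $b=\mathcal R\Phi_0$ for real $0<|w|<r$.

The function $\mathcal R\Phi_0$ is holomorphic in $i\Omega_r$, so $b$ continues across $[-iy_1,iy_1]$. Since $y_1<y_0$ was arbitrary, $b$ is holomorphic in $\mathbb C\setminus\{\pm iy_0\}$. By Lemma 3.1 it is entire and bounded, hence constant. Subtracting this constant from $\phi$ and $u$, we may assume $b=0$.

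*Step 2: An Abel equation.* We now have $W(y_0,w;0,\phi)=W(-y_0,w;0,\phi)$ for real $w\ne0$. By analytic continuation, this holds in both half-planes. It also holds for their boundary values at $w=\pm i\zeta$, $0<\zeta<y_0$.

For $|y|\le\zeta$, set $\Delta(y)=W(y,i\zeta;0,\phi)-W(y,-i\zeta;0,\phi)$. In either half-plane, this difference continues beyond $\pm\zeta$ as a homogeneous solution with zero mismatch. As in (3.9),
$$
\Delta(\zeta)e^{\mp i\lambda\tau_1}=\Delta(-\zeta)e^{\pm i\lambda\tau_2}
$$
for both signs. Hence $\Delta(\pm\zeta)=0$ for nonresonant $\zeta$, and for all $\zeta$ by continuity. Explicitly, $\Delta(\zeta)=0$ reads
$$
\int_0^\zeta\phi(y)\cosh\Big(\lambda\int_y^\zeta\frac{p\,d\eta}{\sqrt{\zeta^2-\eta^2}}\Big)\frac{p(y)\,dy}{\sqrt{\zeta^2-y^2}}=0,\qquad0<\zeta<y_0. \tag{3.11}
$$

The kernel is positive, so $\phi$ cannot have a nonzero leading Taylor term at $0$. Thus $\phi$ vanishes near $0$.

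Away from $0$, the kernel equals $(\zeta-y)^{-1/2}$ times a smooth positive function. Convolve (3.11) with $\zeta^{-1/2}$ and differentiate. The result is a homogeneous Volterra equation of the second kind with locally bounded kernel. So $\phi=0$ on $(0,y_0)$.

The same argument applies to $y<0$. Therefore $\phi=u=0$, and $f=0$. ∎

## 4. Limiting absorption principle

We return to waves in class (I) or (II), and write $K=K_0$. Since $\Pi(mvh)=0$ for $h\in L_0^2$, Duhamel's formula gives
$$
E+K*E=S,\qquad S(t)=\mathcal E\Pi f_0+\mathcal S_0(t)f_0. \tag{4.1}
$$
The operator $K(t)$ maps $L_0^2$ boundedly into $H^1$, so it is compact. It is Lipschitz in $t$ in operator norm, because $\partial_t\langle Kh,\psi'\rangle=\iint e^{-tD}(mvh)\overline{v\psi'}$. Also $K_{j+1}=-\int_t^\infty K_j$.

By Proposition 2.3, each $\widehat K_j(z)$ is compact and $C^{1/2}$ in $\operatorname{Re}z\ge0$. Moreover,
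$$
\widehat K_j(z)=\widehat K_j(0)+z\widehat K_{j+1}(z),\qquad\langle\widehat K_j(0)\phi',\psi'\rangle=\iint m\,\big((-D)^{-j}\phi\big)\overline\psi .
$$
Thus $\widehat K(0)$ and $\widehat K_2(0)$ are self-adjoint, and $\widehat K_1(0)=0$ by parity in $v$. In particular,
$$
\widehat K(z)=\widehat K(0)+z^2\widehat K_2(z). \tag{4.2}
$$
Let $P$ be the orthogonal projection onto the finite-dimensional space $\ker(1+\widehat K(0))$.

**Proposition 4.1.** *(i) The operator $1+\widehat K(z)$ is invertible for $\operatorname{Re}z\ge0$, $z\ne0$.*

*(ii) The operator $P\widehat K_2(0)P$ is invertible on $\operatorname{Ran}P$, and $P\mathcal E\Pi f_0=0$ for every neutral $f_0\in Y$. In class (I), $P=0$.*

*Proof. Step 1: Class (I).* Since $m>0$, we have $\widehat K(0)\ge0$, so $P=0$. For $h=\phi'\in L_0^2$ and $\operatorname{Re}z>0$, parity in $v$ gives
$$
z\langle\widehat K(z)h,h\rangle=\iint m\,\big((z+D)^{-1}vh\big)\overline{vh}.
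$$
Summing over the families and modes, we get
$$
\operatorname{Re}\big[z\langle(1+\widehat K(z))h,h\rangle\big]=\operatorname{Re}z\,\Big(\|h\|_2^2+\sum\int\frac{m|(vh)_k|^2}{|z+ik\omega|^2}\,T\,dH\Big). \tag{4.3}
$$
This proves injectivity for $\operatorname{Re}z>0$.

Suppose $(1+\widehat K(i\lambda))h=0$ with $\lambda\ne0$. Let $z=i\lambda+\varepsilon$ and $\varepsilon\downarrow0$ in (4.3). Then $(vh)_k=0$, and hence $\phi_k=0$, wherever $k\omega=-\lambda$. Set
$$
u_z=z(z+D)^{-1}\phi=\frac z{1-e^{-zT}}\int_0^Te^{-zs}e^{-sD}\phi\,ds .
$$
For $z=i\lambda$, the integral vanishes on resonant orbits. Since $\phi\in C^{1/2}$, Lemma 2.1 shows that it is $C^{1/2}$ in $H/d$, with norm $O(\ell^C)$.

It follows that $u_{i\lambda}$ is locally integrable on each family, and that $\int_{H\in J}|u_{i\lambda}|\lesssim d\,\ell^C$ near the separatrix. For large $H$, $u_{i\lambda}$ is bounded. Near $H=0$ we have $\phi-\phi(0)=O(H^{1/4})$, so (1.2) gives $u_{i\lambda}-\phi(0)=O(H^{-3/4})$. Hence $mu_{i\lambda}\in L^1$.

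The inequalities $|1-e^{-zT}|\ge\frac12|1-e^{-i\lambda T}|$ and $|1-e^{-zT}|\ge1-e^{-\varepsilon T}$ imply $|u_z|\lesssim|u_{i\lambda}|+T$. So $m(u_z-\phi)$ converges in $L^1$ to a neutral function $f$ with
$$
\mathcal Ef=-\widehat K(i\lambda)h=h,\qquad(i\lambda+D)f=-mvh .
$$
Theorem 1.2 gives $h=0$. The Fredholm alternative proves (i).

*Step 2: Class (II).* By (1.3), $(1+\widehat K)\widehat E=\widehat S$ for $\operatorname{Re}z>0$. It also gives, as $\varepsilon\downarrow0$,
$$
\|\widehat E(\varepsilon)\|_2=O(\varepsilon^{-2}),\qquad\|\widehat E(z_0+\varepsilon)\|_2=o(\varepsilon^{-1/2})\quad(\operatorname{Re}z_0\ge0,\ z_0\ne0).
$$
Take $f_0=mvh$ with $h\in L_0^2$ smooth, so that $S=Kh$. If $g$ is orthogonal to the range of $1+\widehat K(z_0)$, the $C^{1/2}$ bound on $\widehat K$ gives
$$
-\langle h,g\rangle=\langle\widehat S(z_0),g\rangle=\lim_{\varepsilon\downarrow0}\big\langle(\widehat K(z_0+\varepsilon)-\widehat K(z_0))\widehat E(z_0+\varepsilon),g\big\rangle=0 .
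$$
Hence $g=0$, which proves (i).

Now let $g\in\operatorname{Ran}P$ satisfy $P\widehat K_2(0)g=0$. Choose $\tilde g$ with $(1+\widehat K(0))\tilde g=-\widehat K_2(0)g$. By (4.2),
$$
(1+\widehat K(\varepsilon))^*(g+\varepsilon^2\tilde g)=o(\varepsilon^2).
$$
Pairing with $\widehat E(\varepsilon)$ again gives $\langle h,g\rangle=0$ for all smooth $h$, so $g=0$.

Finally, for any neutral $f_0\in Y$,
$$
P\mathcal E\Pi f_0=\lim_{\varepsilon\downarrow0}\varepsilon P\widehat S(\varepsilon)=\lim_{\varepsilon\downarrow0}\varepsilon^3P\widehat K_2(\varepsilon)\widehat E(\varepsilon)=0 .\qquad∎
$$

## 5. Proof of the main theorem

Write $[G]=\sup_{t\ge0}\langle t\rangle^{3/2}\|G(t)\|$.

### 5.1. Landau damping

**Lemma 5.1.** *Let $\mathcal K$ be a norm-continuous operator kernel with $[\mathcal K]<\infty$. Suppose $1+\widehat{\mathcal K}(z)$ is invertible for $\operatorname{Re}z\ge0$. Then the solution of $G+\mathcal K*G=\Gamma$ satisfies $[G]\lesssim[\Gamma]$.*

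*Proof.* The operator-valued Paley–Wiener theorem [Pr, Theorem 0.7] states that an integrable kernel with this invertibility property has an integrable resolvent kernel. So $(1+\mathcal K*)^{-1}$ is causal and bounded on $L^1$ and $L^\infty$. In particular, $\|G\|_{L^1}\lesssim[\Gamma]$.

With $\varpi=(1+\varepsilon t)^{3/2}$ and $0<\varepsilon<1$,
$$
\varpi G+\mathcal K*(\varpi G)=\varpi\Gamma+\int_0^t\mathcal K(t-s)(\varpi(s)-\varpi(t))G(s)\,ds .
$$
The part $s<t/2$ of the integral is $O(\|G\|_{L^1})$. For $s>t/2$ we have $|\varpi(s)-\varpi(t)|\lesssim\varpi(s)\min(1,\varepsilon(t-s))$. That part is therefore $O(\varepsilon^{1/2}\sup_{[0,t]}\varpi\|G\|)$, and it can be absorbed for small fixed $\varepsilon$. ∎

*Proof of (1.4).* By Proposition 4.1(ii), there is a unique $h_0\perp\operatorname{Ran}P$ with $(1+\widehat K(0))h_0=\mathcal E\Pi f_0$. For $j=0,1,2$, set
$$
\Gamma_j=\mathcal S_jf_0-K_{j+1}h_0,\qquad\mathcal K_j=K_j+(2K_{j+1}+K_{j+2})P .
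$$
Then $[\Gamma_j]\lesssim\|f_0\|_Y$, and $E-h_0$ solves (4.1) with source $\Gamma_0$. By (4.2),
$$
1+\widehat{\mathcal K}_0(z)=(1+\widehat K(z))\big(1-P+(1+z^{-1})^2P\big). \tag{5.1}
$$
This is invertible for $\operatorname{Re}z\ge0$, $z\ne0$. At $z=0$ it equals $1+\widehat K(0)+\widehat K_2(0)P$, which is invertible by Proposition 4.1(ii).

Let $G_0+\mathcal K_0*G_0=\Gamma_0$, and define $G_{j+1}=-\int_t^\infty G_j$ successively. Integrating from infinity gives
$$
\begin{aligned}
G_1+\mathcal K_0*G_1&=\Gamma_1+\mathcal K_1G_1(0),\\
G_2+\mathcal K_0*G_2&=\Gamma_2+\mathcal K_2G_1(0)+\mathcal K_1G_2(0).
\end{aligned}
$$
Three applications of Lemma 5.1 yield $\sum[G_j]\lesssim\sum[\Gamma_j]$.

By (5.1) and uniqueness for Volterra equations,
$$
E-h_0=G_0+2P\int_0^tG_0+P\int_0^t\!\int_0^sG_0 .
$$
Hence $E=E_0+tE_1+E^d$, where
$$
E^d=G_0+P(2G_1+G_2),\qquad E_1=-PG_1(0),\qquad E_0=h_0-P(2G_1(0)+G_2(0)).
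$$
These satisfy
$$
[E^d]+\|E_0-h_0\|_2+\|E_1\|_2\lesssim\sum_{j\le2}[\Gamma_j]. \tag{5.2}
$$
This proves (1.4). The assertions for class (I) follow from $P=0$. ∎

### 5.2. Optimality of the rate

Define
$$
f_+=(1-\Pi)f_0+D^{-1}(mvE_0)-D^{-2}(mvE_1)-\int_0^\infty e^{sD}(mvE^d(s))\,ds. \tag{5.3}
$$
Take $f_0=\chi(H)e^{in\theta}$ with $0\ne\chi\in C_c^\infty((0,H_*))$. Then $h_0=0$. By (2.3) and (5.2), $\|f_+-f_0\|_{L^2}\to0$ as $n\to\infty$. Fix $n$ so that $(f_+)_n$ is not identically zero on the trapped family.

For real $\chi_1\in C_c^\infty((0,x_*))$ and $t\ge1$, set
$$
\psi_t(x)=t^{-1}\chi_1(x)e^{-in\omega(U(x))t},\qquad\text{so that }\ \|\psi_t'\|_2\lesssim1 .
$$
Let $g$ be smooth and compactly supported away from the levels $H=0$ and $H=H_*$. On its support, the only critical point of $v\mapsto\omega(U(x)+v^2/2)$ is $v=0$, and it is nondegenerate by (1.2). Stationary phase gives, uniformly on $\operatorname{supp}\chi_1$,
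$$
\int e^{-tD}(1-\Pi)g\,dv=t^{-1/2}\sum_{k\ne0}c_k(x)g_k(U(x))e^{-ik\omega(U(x))t}+o(t^{-1/2}).
$$
Here $c_k$ is smooth and $|c_k|=(2\pi/|k\omega'(U(x))|)^{1/2}$. By the Riemann–Lebesgue lemma, for fixed $s$ and $j\le2$,
$$
t^{3/2}\langle\mathcal S_j(t-s)g,\psi_t'\rangle\to\mathcal Q\big(e^{sD}(-D)^{-j}g\big),\qquad\mathcal Q(g)=\int\chi_1c_n\,g_n(U(x))\,dx. \tag{5.4}
$$
The functional $\mathcal Q$ is bounded on $L^2(\mathbb T\times\mathbb R)$. Choose $\chi_1$ so that $\mathcal Q(f_+)\ne0$.

The limit (5.4) also holds for $g=mvh$ with $h\in L_0^2$. Indeed, by Proposition 2.3 we may assume that $h$ is smooth. Intervals $J$ sufficiently close to $H=0$ do not contribute, and the noncentral series converges uniformly by (2.5). This reduces the claim to finitely many $J$.

The affine terms in (4.1) cancel, which leaves
$$
E^d=\mathcal S_0f_0-K_1E_0-K_2E_1-K*E^d .
$$
Suppose $t^{3/2}\|E^d(t)\|_2\to0$, and pair this identity with $t^{3/2}\psi_t'$. The left side tends to zero, and so does the part $s>t/2$ of the convolution. For $s<t/2$ we use (5.4) and dominated convergence. We obtain $\mathcal Q(f_+)=0$, a contradiction.

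Thus (1.5) holds for $f_0$, and hence for its real or imaginary part. This completes the proof of Theorem 1.1. ∎
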